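# Surface bundles over surfaces are virtually flat

Claude

*Autonomous unpublished manuscript*

**Abstract** Let $M$ be a closed orientable surface of genus at least two. It is an open question whether every $M$-bundle over a closed surface is flat. We prove that every such bundle becomes flat over a finite covering of the base. No covering is needed if the monodromy along some non-separating simple closed curve is pseudo-Anosov, so all atoroidal bundles are flat. Every bundle also becomes flat once twelve handles with trivial monodromy are added to the base. As an application to surface braid groups, we realise a finite-index subgroup of the point-pushing group by homeomorphisms.

**AMS Classification** 57R30, 57K20; 20F36

**Keywords** Surface bundle, flat connection, mapping class group, braid group, splitting problem

## 1 Introduction

Let $M$ be a closed surface, and let $F_n(M)$ be the space of ordered $n$-tuples of distinct points of $M$. Fadell and Neuwirth [FaN] proved that forgetting the last point defines a bundle $F_{n+1}(M)\to F_n(M)$ whose fibre is a punctured surface. The search for a cross-section leads to a splitting problem for pure braid groups. Gonçalves and Guaschi studied this problem for the projective plane in [GG1], and completed its solution for all closed surfaces in [GG2].

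Instead of one horizontal submanifold, one may ask for a family of them that fills the total space. A smooth bundle is *flat* if it carries a smooth foliation, complementary to the fibres, whose leaves cover the base. This is again a splitting problem. From now on, surfaces and bundles are oriented. If $M$ has genus at least two, an $M$-bundle over $S$ is determined by its monodromy $\rho\colon\pi_1(S)\to\operatorname{Mod}(M)$ [EE]. It is flat exactly when the pull-back by $\rho$ of the following sequence splits:

$$1\longrightarrow \operatorname{Diff}_0(M)\longrightarrow \operatorname{Diff}^+(M)\longrightarrow \operatorname{Mod}(M)\longrightarrow 1. \tag{1}$$

Kerckhoff showed that (1) splits over finite subgroups [Ke]. Morita constructed bundles over $6$-manifolds that are not flat over any finite covering [Mo], and Markovic proved that in large genus $\operatorname{Mod}(M)$ does not even lift to the homeomorphism group [Ma].

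When the base is a surface, the question of whether every bundle is flat is raised in [KM, BCS, MT]. Kotschick and Morita proved that any bundle becomes flat after enough handles with trivial monodromy are added to the base [KM]. The number of handles they use is a commutator length in $\operatorname{Diff}_0(M)$, and such lengths are unbounded [BHW]. In the opposite direction, Bestvina, Church and Souto showed that certain Atiyah–Kodaira bundles have no flat connection invariant under their deck transformations [BCS].

Our main theorem answers the question up to finite coverings. In the next three statements, $M$ is closed of genus at least two and $S$ is a closed surface.

**Theorem 1** *Every $M$-bundle over $S$ becomes flat when pulled back to a suitable finite unbranched covering of $S$.*

Under a simple hypothesis on the monodromy, the covering is unnecessary.

**Theorem 2** *An $M$-bundle over $S$ is flat if its monodromy along some non-separating simple closed curve is pseudo-Anosov.*

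In particular, every atoroidal bundle is flat, including those constructed by Kent and Leininger [KL]. We also make the theorem of Kotschick and Morita uniform, without attempting to optimise the constant.

**Theorem 3** *Let $S'$ be obtained by adding twelve handles to $S$, and let $S'\to S$ collapse these handles. Then the pull-back to $S'$ of every $M$-bundle over $S$ is flat.*

Theorem 1 is the case $Q=\varnothing$ of the next result. Here $\operatorname{Mod}(M,Q)$ is the group of mapping classes fixing each point of $Q$.

**Theorem 4** *Let $M$ and $S$ be closed surfaces, and let $Q\subset M$ be a finite set with $\chi(M\setminus Q)<0$. Every homomorphism $\pi_1(S)\to\operatorname{Mod}(M,Q)$ lifts, on a subgroup of finite index, to an action by homeomorphisms of $M$ that fix $Q$ and restrict to $C^\infty$ diffeomorphisms of $M\setminus Q$.*

The monodromy of $F_2(M)\to F_1(M)$ is the point-pushing homomorphism, so we obtain:

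**Corollary 5** *If $M$ has genus at least two and $q\in M$, then a finite-index subgroup of the point-pushing group $\pi_1(M,q)\subset\operatorname{Mod}(M,\{q\})$ is realised by homeomorphisms that are smooth away from $q$.*

Up to finite index, this answers a question in [MT, Section 2]. By [BCS], no such realisation is differentiable at $q$.

The proofs start from the observation that each generator occurs only twice in the relator of a surface group. In Section 2 we use this to choose representatives of the generators for which the value of the relator preserves a geodesic lamination, and we deduce Theorem 3. In Section 3 we use a pseudo-Anosov curve to compress the error in the relation into small discs, where it can be cancelled exactly. This gives Theorem 2. Theorem 4 is proved in Section 4.

## 2 Homeomorphisms and geodesic laminations

In this section we construct the homeomorphisms needed later and prove Theorem 3. Throughout, $M\setminus Q$ has a fixed complete hyperbolic metric of finite area, and $\operatorname{Mod}=\operatorname{Mod}(M,Q)$.

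### 2.1 Notation and known results

Let $\mathcal H$ be the group of orientation-preserving homeomorphisms of $M$ fixing $Q$ pointwise, with the uniform topology. Its identity component $\mathcal H_0$ is open, and $\operatorname{Mod}=\mathcal H/\mathcal H_0$. Let $\mathcal D\subset\mathcal H$ consist of the $C^\infty$ diffeomorphisms that are the identity near $Q$. *Convergence of maps always means uniform convergence.* We write $[x,y]=xyx^{-1}y^{-1}$ and ${}^gx=gxg^{-1}$.

We use three facts about these groups. The first two follow from relative smoothing of surface homeomorphisms [Mu] and the deformation theorem of [EK]. The third is contained in [BIP, Theorem 1.18].

**(F1)** $\mathcal D$ is dense in $\mathcal H$.

**(F2)** Let $X_0,X_1,X_2\subset M\setminus Q$ be compact, with $X_0\cap X_1\cap X_2=\varnothing$. There are compact sets $X_j'\subset M\setminus X_j$ with the following property. If $e_n\to1$ in $\mathcal D$, then $e_n=e_{n,0}e_{n,1}e_{n,2}$ for large $n$, where $e_{n,j}\in\mathcal D$ is supported in $X_j'$ and $e_{n,j}\to1$.

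**(F3)** In the identity component of the group of compactly supported diffeomorphisms of an open disc or annulus, every element is a product of two commutators. For the disc, this component is the whole group. For the annulus, the group of components is infinite cyclic, generated by a Dehn twist.

A *pseudo-Anosov lamination* is the attracting geodesic lamination of a pseudo-Anosov class. It is compact and minimal, and its complementary regions are ideal polygons with at most one puncture. Two distinct ones are transverse. For a mapping class $\psi$, the notation $\psi\mu$ means a geodesic lamination. For a homeomorphism $G$, the notation $G(\mu)$ means the actual image.

Let $\varphi$ be pseudo-Anosov, with attracting and repelling laminations $\lambda$ and $\lambda^*$. Let $s(\varphi)$ be the number of singular points of its foliations, all points of $Q$ being counted as singular. This is also the number of complementary regions of $\lambda^*$, and it is bounded in terms of $(M,Q)$. We recall two more facts [McP, Pa, Iv].

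**(F4)** The stabiliser $\mathcal E$ of $\{\lambda,\lambda^*\}$ is virtually cyclic. A pseudo-Anosov class that fixes one of these laminations fixes both. In particular, if $\beta\notin\mathcal E$ then $\beta\lambda\notin\{\lambda,\lambda^*\}$.

**(F5)** If $\beta\lambda\ne\lambda^*$, then $\beta\varphi^n$ is pseudo-Anosov for large $n$. Its attracting and repelling laminations converge projectively to $\beta\lambda$ and $\lambda^*$.

### 2.2 Products of commutators

**Lemma 6** *Let $\lambda,\mu$ be pseudo-Anosov laminations. Every $\psi\in\operatorname{Mod}$ has a representative $G\in\mathcal H$ with $G(\lambda)=\psi\lambda$ and $G(\mu)=\psi\mu$.*

*Proof* We may assume that $\lambda\neq\mu$. The construction is that of Casson and Bleiler [CB, Lemma 6.1]. A lift of $\psi$ acts on the circle at infinity, and hence on geodesics. Send the intersection point of two leaves to the intersection point of their images. This gives a homeomorphism $\lambda\cap\mu\to\psi\lambda\cap\psi\mu$ that is monotone along each leaf. Every half-leaf of either lamination meets the other lamination, so the map extends linearly over the complementary segments of the leaves.

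The components of $M\setminus(\lambda\cup\mu)$ are discs containing at most one point of $Q$, and all but finitely many are unmarked quadrilaterals. Extend bilinearly over these quadrilaterals, and arbitrarily over the other components, respecting $Q$. A convergent sequence of distinct quadrilaterals tends to a point or to a complementary segment, so the extension is continuous. Its lift is equivariant for the automorphism defined by $\psi$, so it represents $\psi$. ∎

**Proposition 7** *Let $k=\prod_i[c_i,d_i]$ in $\operatorname{Mod}$, and let $\mu$ be a pseudo-Anosov lamination. There are representatives $C_i,D_i\in\mathcal H$ of $c_i,d_i$ such that $K=\prod_i[C_i,D_i]$ satisfies $K(\mu)=k\mu$.*

*Proof* Spell out $k$ as a word $g_1\cdots g_r$ in the letters $c_i^{\pm1},d_i^{\pm1}$, and put $\mu_j=g_{j+1}\cdots g_r\mu$. Thus $\mu_r=\mu$ and $\mu_0=k\mu$. It suffices that the representative of each $g_j$ send $\mu_j$ to $\mu_{j-1}$. A letter $g$ occurs once as $g_i=g$ and once as $g_j=g^{-1}$. Its representative $G$ is therefore subject to just two conditions, $G(\mu_i)=g\mu_i$ and $G(\mu_{j-1})=g\mu_{j-1}$. Apply Lemma 6. ∎

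With this notation, put $L_G=\mu_i\cup\mu_{j-1}$. Let $K^{(j)}$ be the product of the representatives of $g_{j+1},\dots,g_r$, so that $K^{(j)}(\mu)=\mu_j$. Replacing each $G$ by $Gx_G$ multiplies $K$ on the right by a product of the elements

$$(K^{(i)})^{-1}x_GK^{(i)}\qquad\text{and}\qquad (K^{(j-1)})^{-1}x_G^{-1}K^{(j-1)}. \tag{2}$$

If the support of $x_G$ misses $L_G$, then the supports of these elements miss $\mu$.

### 2.3 A model for a pseudo-Anosov class

Let $\varphi$ be pseudo-Anosov, with dilatation $\kappa$ and attracting lamination $\lambda$. We describe a standard representative of $\varphi$, analogous to the DA maps of Smale and Williams [Wi].

Cut $M$ along all the unstable separatrices of the pseudo-Anosov homeomorphism. At a singular point with $m$ prongs, insert $m$ strips $\mathbb R\times[0,1]$ with coordinates $(t,r)$. Their lower edges are attached to the $m$ lines created by the cut. Their upper edges are glued to form an $m$-pronged star with centre $(0,1)$. The strips are made thinner as $|t|\to\infty$, so that the result is again $M$. The two half-strips along a prong form a *spike*.

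The unstable foliation extends by horizontal lines. The stable foliation extends by vertical segments, with transverse measure $|dt|$, and we use this measure as length along unstable leaves. The homeomorphism extends to a representative $T\in\mathcal H$ of $\varphi$ which permutes the strips by the formula

$$T(t,r)=(\kappa t,r^2).$$

Let $P\supset Q$ be the set of centres. The complement $\Lambda$ of $\{r>0\}$ is the image of $\lambda$ under an element of $\mathcal H_0$ (see [Le]).

On each prong choose a point with $1<|t|<\kappa$. Take these points on non-periodic stable leaves that belong to distinct $T$-orbits. From each strip remove the part of $\{r>1/2\}$ lying strictly between its two chosen values of $t$. This removes an open disc about each point of $P$. What remains is a train track neighbourhood $N$, foliated by compact arcs of stable leaves, called *ties*. Collapsing the ties gives a map $\pi\colon N\to\tau$ onto a finite graph, whose vertices are called *switches*. The following properties are immediate.

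**(M1)** We have $T(N)\subset\operatorname{int}N$ and $\bigcap_{n\ge0}T^n(N)=\Lambda$. Every forward orbit outside $P$ enters $\operatorname{int}N$. If $X\subset M\setminus\Lambda$ is compact, then $T^{-n}(X)$ eventually lies in any given neighbourhood of $P$.

**(M2)** $T$ maps ties into ties. The induced map $f\colon\tau\to\tau$ multiplies lengths by $\kappa$, and sends no switch to a switch.

The geodesic lamination $\lambda$ also has a train track neighbourhood with smooth ties, and any two such neighbourhoods of a lamination have a common splitting [PH, Sections 1.6 and 2.8]. Hence, after replacing $N$ by $T^n(N)$ for some large $n$ and conjugating by an element of $\mathcal H_0$, we may assume:

**(M3)** $\lambda\subset\operatorname{int}N$, and the ties are arcs of a smooth foliation transverse to $\lambda$.

We call $(T,N)$ a *model* for $\varphi$. If an element of $\mathcal H_0$ preserves $N$ and permutes its ties, we may conjugate $T$ by it, transporting $\Lambda$, $P$ and the lengths. Properties (M1)–(M3) persist, and we call the result a model too. A *slide* is a homeomorphism that is the identity outside $N$ and maps each tie to itself. Slides belong to $\mathcal H_0$.

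**Lemma 8**

(a) *If $v$ is a slide, then $T^nvT^{-n}\to1$ as $n\to+\infty$.*

(b) *If $w\in\mathcal H_0$ preserves $\Lambda$, then $w$ is a limit of elements $w'\in\mathcal H_0$ that satisfy $T^{-n}w'T^n\to1$ as $n\to+\infty$.*

*Proof* (a) The map $T^nvT^{-n}$ is supported in $T^n(N)$, and preserves the image under $T^n$ of each tie. The diameters of these images tend uniformly to zero. Otherwise, by (M1), $\Lambda$ would contain a non-degenerate subarc of a tie.

(b) The lift of $w$ that commutes with the deck group preserves each lifted leaf of $\Lambda$, with its orientation. So $w$ moves the points of $\Lambda$ along their leaves by a signed length $\delta$, which is continuous and bounded.

On each prong, choose an increasing homeomorphism that fixes the centre and whose displacement, for large $|t|$, is the mean of the displacements on the two sides of the spike. Extend $\delta$ over each strip by

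$$\delta(t,r)=(1-r)\,\delta(t,0)+r\,\delta(t,1).$$

Moving points by $\delta$ is a homeomorphism of each horizontal line. Far along a spike, $\delta$ lies between its values at the two ends of a short vertical arc. Hence $\delta$ is still continuous at the points of $\Lambda$, and we obtain $\bar w\in\mathcal H_0$ that agrees with $w$ on $\Lambda$. The map $T^{-n}\bar wT^n$ moves points along unstable leaves by at most $\kappa^{-n}\sup|\delta|$, so it tends to $1$.

Now $u=\bar w^{-1}w$ fixes $\Lambda$ pointwise. We claim that $u$ is a limit of homeomorphisms $u'$ with compact support in $M\setminus\Lambda$. Take a vertical arc $J$ crossing a spike far from the centre. By uniform continuity, $u(J)$ is a short arc in the same spike with the same ends. Both arcs thus lie in a box of small diameter. By the Schoenflies theorem, a modification supported in this box makes $u$ fix $J$ pointwise. Do this in every spike.

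Points beyond these arcs are close to $\Lambda$, so they are moved very little, and we replace $u$ by the identity there. The resulting map is supported in finitely many disjoint closed discs whose interiors miss $\Lambda$. Conjugating it by a homeomorphism close to $1$ that pushes these discs into their interiors proves the claim.

By (M1), $T^{-n}u'T^n\to1$. We may therefore take $w'=\bar wu'$. ∎

*Proof of Theorem 3* Here $Q=\varnothing$. Take a model for any pseudo-Anosov class. Apply Proposition 7 to the monodromies of standard generators of $\pi_1(S)$, for which $k=1$. After a conjugation, we obtain representatives whose product of commutators $K\in\mathcal H_0$ preserves $\Lambda$. By Lemma 8(b), $K$ is a limit of conjugates of elements arbitrarily close to $1$.

By (F1), there are therefore smooth representatives whose product of commutators has the form $K'=e\cdot{}^Xe'$, where $X,e,e'\in\mathcal D$ and $e,e'$ are as close to $1$ as we wish. Cover $M$ by three open discs. By (F2) and (F3), each of $e$ and $e'$ is a product of six commutators in $\operatorname{Diff}_0(M)$. So $K'^{-1}$ is a product of twelve commutators in $\operatorname{Diff}_0(M)$, and we assign these to the new handles. ∎

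### 2.4 Adapting the model to a second lamination

We shall need a translate of $\lambda$ that lies in $N$. The following lemma will provide one.

**Lemma 9** *Let $\beta\in\operatorname{Mod}$, and suppose that $\nu=\beta\lambda$ differs from $\lambda^*$. If $s(\beta\varphi^n)\le s(\varphi)$ for all large $n$, then $\varphi^n\nu\to\lambda$ in the Hausdorff topology.*

*Proof* Say that a geodesic in the universal covering of $M\setminus Q$ *divides* a region of $\widetilde{\lambda^*}$ if at least two ideal vertices of that region lie strictly on each side of it. This is an open condition on the geodesic.

A filling pair of measured laminations determines a quadratic differential, which depends continuously on the pair [GM]. Let $\omega$ correspond to $(\nu,\lambda^*)$. By (F5), it is a limit of differentials associated with the classes $\beta\varphi^n$. The number of singular points cannot increase in the limit, so $\omega$ has at most $s(\varphi)$ of them.

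On the other hand, the $s(\varphi)$ regions of $\lambda^*$ correspond to the components of the graph formed by the singular points of $\omega$ and its saddle connections in the direction of $\lambda^*$ [Le]. So there are no such saddle connections. The vertices of each lifted region are thus the ends of the separatrices from a single singular point. A regular leaf of the transverse foliation meets at most one of these separatrices. Regular leaves correspond to a dense set of leaves of $\tilde\nu$, so no leaf of $\tilde\nu$ divides a region.

Since $\varphi\lambda^*=\lambda^*$, the same holds for every $\varphi^n\nu$, and hence for every limit of a subsequence of these laminations. Such a limit contains $\lambda$. Any further leaf would be a diagonal of a region of $\tilde\lambda$, or would join one of its vertices to a cusp. The vertices of that region alternate with those of a region of $\widetilde{\lambda^*}$, which this leaf would divide. Hence the limit is $\lambda$. ∎

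**Lemma 10** *Let $\nu\ne\lambda$ be a pseudo-Anosov lamination such that $\varphi^n\nu\to\lambda$ in the Hausdorff topology. Put $\mu=\varphi^n\nu$, with $n$ sufficiently large. There are a model $(T,N)$ and a slide $v$ such that $A=vT$ satisfies*

$$A(\varphi^{-1}\mu)=\mu\qquad\text{and}\qquad \mu\cap A(\mu)\cap A^2(\mu)=\varnothing. \tag{3}$$

*Proof* Start with any model. For large $n$, the distinct laminations $\mu$ and $\mu'=\varphi^{-1}\mu$ lie in $\operatorname{int}N$ and are transverse to the ties, by (M3).

The trace of a compact geodesic lamination on a transversal has box dimension zero [BS]. Locally, $Z=\mu\cap\mu'$ is a Lipschitz image of a product of two such traces, so it has Hausdorff dimension zero. As the ties belong to a smooth foliation, the compact set $\pi(Z)$ misses an interval in each edge of $\tau$.

By (M2), the switches have a neighbourhood $O$ with $f(O)\cap O=\varnothing$. Expanding the missed intervals gives a homeomorphism of $\tau$ that fixes the switches and carries $\pi(Z)$ into $O$. It is induced by some $\theta\in\mathcal H_0$ that preserves $N$ and permutes the ties. Replace $T$ by $\theta^{-1}T\theta$. For this model,

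$$f(\pi(Z))\cap\pi(Z)=\varnothing. \tag{4}$$

The laminations $T(\mu')$ and $\mu$ lie in $\operatorname{int}N$ and are transverse to the ties. Their lifted leaves have the same pairs of ends. A bi-infinite train path is determined by its ends [PH, Section 1.5], so corresponding leaves cross the same ties. The order of the leaves on a tie is also determined by their ends. This gives a homeomorphism $T(\mu')\to\mu$ that moves points along ties and is increasing on each tie.

We extend it to a slide $v$. Over the interior of an edge, extend affinely across the complementary intervals of each tie. Near a switch, prolong the removed region by a short horizontal band missing both laminations. Use the identity on this band, and extend affinely on either side of it. Increasing homeomorphisms of an interval form a convex set, so a partition of unity on $\tau$ glues these extensions.

Now $A=vT$ sends $\mu'$ to $\mu$, and $\pi A=f\pi$ on $N$. By (4), $A(Z)\cap Z=\varnothing$. Since $Z=\mu\cap A^{-1}(\mu)$, this proves (3). ∎

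**Lemma 11** *Let $A=vT$, where $v$ is a slide. Let $C\in\mathcal H$ represent a class that does not fix $\lambda$. If $W,W'\subset M$ are non-empty and open, then $CA^n(W)\cap A^n(W')\ne\varnothing$ for all large $n$.*

*Proof* Choose leaves $\ell,\ell'$ of $\tilde\Lambda$ and a lift $\tilde C$ such that the ends of $\tilde C(\ell)$ and $\ell'$ are linked. Let $R$ and $R'$ be the unions of the lifted ties meeting $\ell$ and $\ell'$. Then $\tilde C(R)\cap R'$ is bounded.

It follows that there are segments $I\subset\ell$ and $I'\subset\ell'$ with the following property: if arcs $\alpha$ and $\alpha'$ cross the same ties as $I$ and $I'$, then $\tilde C(\alpha)$ meets $\alpha'$. Indeed, prolong the arcs within $R$ and $R'$ to lines with the same ends as $\ell$ and $\ell'$. Linking forces an intersection. If $I$ and $I'$ are long enough, it cannot involve the added parts.

By (M1), some forward image of $W$ under $A$ meets $\operatorname{int}N$. It therefore contains an arc $\gamma$ crossing the same ties as a segment $J$ of a leaf of $\Lambda$. Then $A^n(\gamma)$ crosses the same ties as $T^n(J)$, whose length tends to infinity. By minimality of $\Lambda$, for all large $n$ some lift of $A^n(\gamma)$ contains an arc $\alpha$ as above. The same argument applies to $W'$. ∎

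## 3 The splitting problem in the presence of a pseudo-Anosov curve

The object of this section is the following proposition. Theorem 2 follows from the case $Q=\varnothing$, and marked points will be needed in Section 4.

**Proposition 12** *Let $S$ be a closed surface of genus $h\ge2$, with $h\geq4$ if $Q\ne\varnothing$. Suppose that $\rho\colon\pi_1(S)\to\operatorname{Mod}$ is pseudo-Anosov on some non-separating simple closed curve, and that its image is not virtually cyclic. Then $\rho$ lifts to an action by elements of $\mathcal H$ that are smooth away from $Q$. The germs of this action at each point of $Q$ form a free abelian group of rank at most two.*

### 3.1 Cancelling an error supported in discs

We begin with a telescoping identity, which appears in [BIP, Section 2.2].

**Lemma 13** *Suppose that $Y,G(Y),\dots,G^m(Y)$ are pairwise disjoint. Let $\xi_0,\dots,\xi_m$ be supported in $Y$, with $\xi_m\cdots\xi_0=1$. Put $W=\prod_{j=1}^m{}^{G^j}(\xi_{j-1}\cdots\xi_0)$. Then*

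$$WGW^{-1}=G\prod_{j=0}^m{}^{G^j}\xi_j .$$

*Proof* On $G^j(Y)$, the map $(G^{-1}WG)W^{-1}$ is the conjugate by $G^j$ of $(\xi_j\cdots\xi_0)(\xi_{j-1}\cdots\xi_0)^{-1}=\xi_j$. Elsewhere it is the identity. ∎

Let $A,C\in\mathcal H$ be smooth away from $Q$. A *ladder* for $(A,C)$ consists of smooth closed discs $U,Y,Z\subset M\setminus Q$ and integers $0<m_1<\dots<m_6$ such that:

- the discs $U$, $A^j(Y)$ and $A^j(Z)$, for $0\le j\le m_6$, are pairwise disjoint;
- $C(U)=Z$;
- the six maps $A^{-m_i}CA^{m_i}$ restrict to one and the same diffeomorphism $g\colon Y\to Z$.

**Lemma 14** *Suppose that we are given finitely many ladders for $(A,C)$, all of whose discs $U$, $A^j(Y)$, $A^j(Z)$ are pairwise disjoint. Let $u\in\mathcal D$ be supported in the interiors of the discs $U$. Then there are $X,W\in\mathcal D\cap\mathcal H_0$ such that*

$$X^{-1}A\cdot{}^CX=W(Au)W^{-1}.$$

*Proof* We treat one ladder. In general, one multiplies the maps obtained from the different ladders, which have disjoint supports.

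Let $\xi_1,\xi_2,\xi_4,\xi_5$ be diffeomorphisms supported in $\operatorname{int}Y$. Put $\xi_3=(\xi_1\xi_2)^{-1}$ and $\xi_6=(\xi_4\xi_5)^{-1}$. Then

$$\xi_6^{-1}\cdots\xi_1^{-1}=1,\qquad \xi_6\cdots\xi_1=[\xi_5^{-1},\xi_4^{-1}]\,[\xi_2^{-1},\xi_1^{-1}].$$

By (F3), we may choose them so that ${}^g(\xi_6\cdots\xi_1)={}^Cu$. Put $X=u^{-1}\prod_i{}^{A^{m_i}}\xi_i$. The ladder conditions give

$$A\cdot{}^CX\cdot X^{-1}=Au\cdot\Big(\prod_i{}^{A^{m_i}}\xi_i^{-1}\Big)\cdot\Big({}^Cu^{-1}\prod_i{}^{A^{m_i}}({}^g\xi_i)\Big).$$

The map $G=Au$ agrees with $A$ on the discs $A^j(Y)$ and $A^j(Z)$. Lemma 13 applies to the first bracket because $\xi_6^{-1}\cdots\xi_1^{-1}=1$. It applies to the second because ${}^g(\xi_6\cdots\xi_1)\cdot{}^Cu^{-1}=1$. So the right-hand side is conjugate to $Au$ by a diffeomorphism supported in these discs. Conjugating by $X^{-1}$ completes the proof. ∎

### 3.2 Construction of the lift

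*Proof of Proposition 12* Put $\Gamma=\pi_1(S)$. We divide the proof into seven steps.

**Step 1: the generators.** Among the non-separating simple closed curves with pseudo-Anosov monodromy, choose one, $a$, for which $s(\rho(a))$ is greatest. Put $\varphi=\rho(a)$, and let $\lambda,\lambda^*,\mathcal E$ be as in Section 2.1. There is a standard presentation

$$\Gamma=\langle a,b,c_2,d_2,\dots,c_h,d_h\mid ak=bab^{-1}\rangle,\qquad k=\prod_{i=2}^h[c_i,d_i]. \tag{5}$$

Write $c=c_2$ and $d=d_2$. We may arrange that neither $b$ nor $c$ lies in the proper subgroup $\Gamma_0=\rho^{-1}(\mathcal E)$, as follows.

If all the $c_i,d_i$ were in $\Gamma_0$, then so would be $bab^{-1}$, and hence $b$ by (F4). This is impossible, so some handle has a generator outside $\Gamma_0$. Move that handle to the front of $k$ by conjugating the preceding ones. Replacing $c$ by $cd$ if necessary, we have $c\notin\Gamma_0$. If now $b\in\Gamma_0$, put $x=ac$. Keep $a$ and $c$, replace $b,d$ by $x^{-1}b,x^{-1}d$, and conjugate the other generators by $x^{-1}$. This gives another generating system satisfying (5), with $b,c\notin\Gamma_0$.

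By (F4), $\nu=\rho(b)\lambda$ is neither $\lambda$ nor $\lambda^*$. Each $ba^n$ is represented by a non-separating simple closed curve. So Lemma 9 applies by the choice of $a$, and $\varphi^n\nu\to\lambda$. Conjugating all the generators by a large power of $a$, we may assume that Lemma 10 applies to $\mu=\rho(b)\lambda$.

**Step 2: topological representatives.** Let $A=vT$ be given by Lemma 10. By (5), $\rho(k)\mu=\varphi^{-1}\mu$. Proposition 7 provides representatives $C_i,D_i$ of $\rho(c_i),\rho(d_i)$ whose product of commutators satisfies $K(\mu)=\varphi^{-1}\mu$. Hence

$$AK(\mu)=\mu. \tag{6}$$

Write $C=C_2$ and $L=L_C$. After conjugating $T$ and $A$ by an element of $\mathcal H_0$ supported in $M\setminus N$, we may assume that $P\cap L=\varnothing$. This does not affect (3) or (6).

**Step 3: room for the ladders.** Write $x\sim x'$ if $x$ and $x'$ lie in the same component of $M\setminus L$. Consider the open sets

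$$O_m=\{(y,z)\in M\times M\mid A^m(y)\sim C^{-1}A^m(z)\}.$$

Any non-empty open set $W\times W'$ meets $O_m$ for all large $m$. Indeed, by Lemma 11 there is a non-empty open set of $y\in W$ for which $z=A^{-m}CA^m(y)$ lies in $W'$. As $L$ is nowhere dense, we may take $A^m(y)\notin L$.

Let $p\in P\setminus Q$. Applying this observation six times, we obtain $0<m_1<\dots<m_6$ and a non-empty open set of pairs $(y,z)$ satisfying

$$p\sim C^{-1}(z),\qquad A^{m_i}(y)\sim C^{-1}A^{m_i}(z)\quad(1\le i\le6). \tag{7}$$

By (M1) and (M2), no positive power of $A$ is the identity on an open set. Choosing a generic such pair for each $p$, we may therefore assume two things. First, the points of $P$ and all the points $A^j(y),A^j(z)$ with $0\le j\le m_6$ are distinct. Second, all the points appearing in (7) are distinct and lie outside $Q$.

Join the two points of each relation in (7) by an arc in $M\setminus(L\cup Q)$, taking the arcs disjoint. Thicken these arcs to disjoint closed discs $\Delta_{p,0},\dots,\Delta_{p,6}$ that miss $L\cup Q$. About each $q\in Q$, choose a further disjoint closed disc $\Delta_q$ that misses all the sets $L_G$.

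Finally, choose smooth closed discs $U_p$ about all $p\in P$, and $Y_p,Z_p$ about the points $y,z$ associated with each $p\in P\setminus Q$. Take them so small that:

- all the discs $U_p$, $A^j(Y_p)$, $A^j(Z_p)$, for $0\le j\le m_6$, are pairwise disjoint;
- for $p\in P\setminus Q$, the discs $U_p$ and $C^{-1}(Z_p)$ lie in $\operatorname{int}\Delta_{p,0}$, and the discs $A^{m_i}(Y_p)$ and $C^{-1}A^{m_i}(Z_p)$ lie in $\operatorname{int}\Delta_{p,i}$;
- for $q\in Q$ and each $G\in\{C_i,D_i\}$, the discs $U_q$ and $G^{-1}(U_q)$ lie in $\operatorname{int}\Delta_q$.

These three conditions persist under small perturbations of $A,C_i,D_i$. All the discs are fixed from now on.

**Step 4: an approximate solution.** By an *approximate solution* we mean a sequence of tuples $(A_n,B_n,C_{i,n},D_{i,n})$ in $\mathcal D$ with the following properties, where $K_n=\prod_i[C_{i,n},D_{i,n}]$.

1. $A_n\to A$, $C_{i,n}\to C_i$ and $D_{i,n}\to D_i$.
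2. $B_n$ represents $\rho(ba^{l_n})$ for some integer $l_n$.
3. For each compact $X\subset M\setminus\mu$, the sets $B_n^{-1}(X)$ eventually lie in any given neighbourhood of $P$.
4. The *error* $e_n$, defined by $A_nK_ne_n=B_nA_nB_n^{-1}$, tends to $1$.

Note that $B_n$ is not required to converge.

To construct one, use Lemma 6 to choose a representative $B$ of $\rho(b)$ with $B(\Lambda)=\mu$. By (5) and (6),

$$B^{-1}AKB=wT,\qquad\text{where } w\in\mathcal H_0\text{ and } w(\Lambda)=\Lambda.$$

Lemma 8(b) gives $w_n\to w$ and $l_n\to\infty$ such that $T^{-l_n}w_nT^{l_n}\to1$. Put

$$A_n=v\,(T^{-l_n}w_nT^{l_n})\,T,\qquad B_n=BT^{l_n},\qquad C_{i,n}=C_i,\qquad D_{i,n}=D_i .$$

Then $A_n\to vT=A$. By Lemma 8(a),

$$B_nA_nB_n^{-1}=B\,(T^{l_n}vT^{-l_n})\,w_nT\,B^{-1}\longrightarrow BwTB^{-1}=AK.$$

Property 3 follows from (M1). All four properties persist if, for each $n$, we replace these homeomorphisms by sufficiently close elements of $\mathcal D$. This is possible by (F1).

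**Step 5: moving the error off $\mu$.** Suppose that $e_n=e_n'x_n$, where $x_n\to1$ in $\mathcal D$. Write $\bar x_n=A_n^{-1}x_nA_n$. Conjugating the equation in property 4 by $x_n$ gives

$$A_n\cdot{}^{\bar x_n}K_n\cdot\bar x_ne_n'=(x_nB_n)A_n(x_nB_n)^{-1}.$$

So we may conjugate all the $C_{i,n},D_{i,n}$ by $\bar x_n$, and replace $B_n$ by $x_nB_n$. The result is an approximate solution with error $\bar x_ne_n'$.

By (3) and (F2), we can write $e_n=e_{n,0}e_{n,1}e_{n,2}$, where $e_{n,j}\to1$ is supported in a fixed compact set missing $A^j(\mu)$. Apply the above operation with $x_n=e_{n,1}e_{n,2}$. The error becomes

$$\bar e_{n,1}\,\bar e_{n,2}\,e_{n,0}=\bar e_{n,1}\,e_{n,0}\,x_n',\qquad\text{where } x_n'=e_{n,0}^{-1}\,\bar e_{n,2}\,e_{n,0}.$$

For large $n$, the map $x_n'$ is supported in a fixed compact set missing $A(\mu)$. Apply the operation again, with $x_n'$. The error becomes $\bar x_n'\,\bar e_{n,1}\,e_{n,0}$. For large $n$, it is supported in a fixed compact subset of $M\setminus\mu$.

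**Step 6: installing the ladders.** Any two orientation-preserving smooth embeddings of a closed disc in an open disc differ by a compactly supported diffeomorphism. For each $p\in P\setminus Q$, fix orientation-preserving diffeomorphisms $Y_p\to Z_p$ and $U_p\to Z_p$. By Step 3, for large $n$ we may multiply $C_{2,n}$ on the right by a diffeomorphism supported in the discs $\Delta_{p,i}$ so that each $(U_p,Y_p,Z_p)$ becomes a ladder for $(A_n,C_{2,n})$. Similarly, multiplying on the right by elements of $\mathcal D$ supported in the discs $\Delta_q$, we make every $C_{i,n}$ and $D_{i,n}$ the identity on every $U_q$, $q\in Q$.

These changes preserve mapping classes. They need not be small, but the change to a generator $G$ is supported in a fixed compact set missing $L_G$. Their effect on $K_n$ is described by (2). The conjugating elements there are formed from the generators before the change, and so converge to the $K^{(j)}$. Hence the new error $e_n$ is again supported in a fixed compact subset of $M\setminus\mu$ for large $n$.

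By property 3, we may now fix $n$ so large that $u=B_n^{-1}e_n^{-1}B_n\in\mathcal D$ is supported in $\bigcup_{p\in P}\operatorname{int}U_p$. We drop the index $n$, and from now on $A,B,C_i,D_i,K$ denote these smooth maps. They satisfy

$$AK=B(Au)B^{-1}. \tag{8}$$

**Step 7: cancelling the error.** We first remove the part $u_q$ of $u$ supported in $U_q$, for each $q\in Q$. Identify $\operatorname{int}U_q\setminus\{q\}$ with $\mathbb R/\mathbb Z\times\mathbb R$, with $q$ at $+\infty$. Then $u_q$ has compact support in this annulus. Choose diffeomorphisms

$$\eta(\theta,t)=(\theta,\eta_0(t)),\qquad \zeta(\theta,t)=(\theta+\zeta_0(t),t)$$

that are the identity for $t\ll0$, with $\eta_0(t)=t+1$ and $\zeta_0(t)=t$ for $t\gg0$. They extend to elements of $\mathcal H_0$. Their germs at $q$ generate $\mathbb Z^2$, while $[\eta,\zeta^j]$ is a $j$-fold Dehn twist of the annulus. These commuting germs are taken from an example in [Ca].

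By (F3), $u_q^{-1}=[\eta,\zeta^j][x_1,x_2][x_3,x_4]$ for some $j$ and some compactly supported diffeomorphisms $x_i$ of the annulus. Multiply $C_2,D_2,\dots,C_4,D_4$ by these six maps. All the $C_i,D_i$ were the identity on $U_q$, so $K$ is replaced by $u_q^{-1}K$. Also replace $A$ by $Au_q$. Then (8) holds with $u_q$ removed from $u$, and the ladders are unaffected.

We may now apply Lemma 14 with $C=C_2$. Let $X,W$ be as in that lemma, and put

$$\hat A=X^{-1}A\cdot{}^CX,\qquad \hat B=X^{-1}BW^{-1},\qquad \hat C_2=C,\qquad \hat D_2=X^{-1}D_2 .$$

For $i\ge3$, let $\hat C_i=X^{-1}C_iX$ and $\hat D_i=X^{-1}D_iX$. The new product of commutators is $\hat K={}^CX^{-1}\cdot KX$. By (8) and Lemma 14,

$$\hat A\hat K=X^{-1}AKX=X^{-1}B(Au)B^{-1}X=\hat B\hat A\hat B^{-1}.$$

This is relation (5). The map $\hat B$ represents $\rho(ba^l)$ for some $l$, and replacing it by $\hat B\hat A^{-l}$ preserves the relation. Every generator now lies in the correct mapping class and is smooth away from $Q$. Its germ at each $q\in Q$ belongs to the group generated by those of $\eta$ and $\zeta$. ∎

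*Proof of Theorem 2* If the monodromy group is not virtually cyclic, then $S$ has genus at least two, and we apply Proposition 12 with $Q=\varnothing$.

Otherwise, the monodromy group has the form $H\rtimes\mathbb Z$ or $H_1*_HH_2$, with $H,H_1,H_2$ finite. Finite subgroups of $\operatorname{Mod}(M)$ lift to $\operatorname{Diff}^+(M)$ [Ke]. Any two lifts of the same finite subgroup are conjugate under $\operatorname{Diff}_0(M)$. Indeed, each preserves a hyperbolic metric, and the harmonic diffeomorphism homotopic to the identity between these metrics [SY] is unique, hence equivariant.

In the first case, we may therefore choose a representative of the generator of $\mathbb Z$ that normalises the lift of $H$ in the required way. In the second, we may choose lifts of $H_1$ and $H_2$ that agree on $H$. In both cases the monodromy group lifts. ∎

## 4 Finite coverings and arbitrary monodromy

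We now remove the hypothesis on the monodromy. We cut the fibre along invariant curves, apply Proposition 12 to the pieces, and glue the resulting actions.

*Proof of Theorems 1 and 4* Let $\rho\colon\Gamma=\pi_1(S)\to\operatorname{Mod}(M,Q)$ be given. We may assume that $S$ is not a sphere, and we replace $S$ by finite coverings without changing notation.

Let $\mathcal C\subset M\setminus Q$ be an essential multicurve, possibly empty, that is maximal among those with finite orbit under $\rho(\Gamma)$. We may assume that $\rho(\Gamma)$ preserves each component of $\mathcal C$ and each of its sides. Fill in the ends of the components of $M\setminus\mathcal C$ with marked points. This gives marked surfaces $(M_j,Q_j)$ and homomorphisms $\rho_j\colon\Gamma\to\operatorname{Mod}(M_j,Q_j)$.

By maximality, no essential curve of $M_j\setminus Q_j$ has a finite orbit. A theorem of Ivanov [Iv] then says that $\rho_j(\Gamma)$ is finite or contains a pseudo-Anosov class. We may thus assume that each $\rho_j(\Gamma)$ is trivial, is infinite cyclic, or contains a pseudo-Anosov class and is not virtually cyclic.

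In the first two cases, $\rho_j$ lifts to diffeomorphisms that are the identity near $Q_j$. In the third, $S$ has genus at least two. Choose a closed curve in $S$ on which $\rho_j$ is pseudo-Anosov. By Scott's theorem [Sc], it lifts to a simple closed curve in some finite covering. If this curve separates, take a double covering to which it lifts and in which the preimages of both sides are connected. Its lifts are then non-separating. A further cyclic covering to which it lifts makes the genus at least four, and Proposition 12 applies.

On a common finite covering, we thus obtain an action $\sigma$ of $\Gamma$ on $M\setminus\mathcal C$ that lifts all the $\rho_j$ and is smooth away from $Q$. Its germs along $\mathcal C$ define a homomorphism $\Gamma\to\mathbb Z^r$ for some $r$. Recall that the mapping classes that are trivial on all the pieces form the free abelian group generated by the Dehn twists about the components of $\mathcal C$ [FM, Chapter 3].

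If $S$ is a torus, the third case does not occur, so $\sigma$ extends by the identity across $\mathcal C$. Composing its generators with powers of fixed twists supported sufficiently near $\mathcal C$ gives a lift of $\rho$.

Otherwise, pass to a covering of genus at least $r+2$. A homomorphism from a surface group to $\mathbb Z$ vanishes on all but one handle of a suitable standard generating system. By induction, there is such a system in which the last four generators have trivial germs along $\mathcal C$. Extend their actions by the identity across $\mathcal C$. They are then the identity on a neighbourhood $N_3$ of $\mathcal C$ consisting of disjoint annuli in $M\setminus Q$. Choose smaller such neighbourhoods $N_1\subset N_2\subset N_3$, each relatively compact in the next.

For every other generator $\gamma$, extend $\sigma(\gamma)|_{M\setminus N_1}$ smoothly across $N_1$, inserting twists so that the result represents $\rho(\gamma)$. Correct the mapping classes of the last four generators by powers of fixed twists supported in $N_3\setminus\overline{N_2}$. These twists commute with each other and with those four maps, so they do not change the last two commutators.

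Let $R$ be the value of the surface relator on the resulting maps. If $N_1$ is thin enough, the successive images of $M\setminus N_2$ under the letters of the relator, acting through $\sigma$, all avoid $N_1$. Hence $R$ is a diffeomorphism supported in $N_2$. It represents the trivial mapping class, so it has no twisting in any component of $N_2$. By (F3),

$$R^{-1}=[x_1,x_2][x_3,x_4],$$

where the $x_i$ are diffeomorphisms supported in $N_2$ and isotopic to the identity. The last four generators are the identity on $N_2$. Multiplying them by $x_1,\dots,x_4$ therefore multiplies the value of the relator by $R^{-1}$. This gives the required lift, and proves Theorem 4. Theorem 1 is the case $Q=\varnothing$. ∎

**Remark 15** The ratio of signature to Euler characteristic is unchanged by finite coverings. By Theorem 1, every value of this ratio attained by a surface bundle with hyperbolic base and fibre is attained by a flat one with the same fibre. In particular, the Atiyah–Kodaira bundles are virtually flat. This is compatible with [BCS], since our foliations need not be invariant under the deck transformations.

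**Remark 16** We do not know whether the covering in Theorem 1 can always be avoided. Theorem 2 does not apply to every bundle: for example, the point-pushing monodromy is reducible along every simple closed curve. A non-flat bundle, if one exists, must have periodic or reducible monodromy along every non-separating simple closed curve. Its obstruction must also disappear both on a finite covering and after adding twelve handles.

## References

[BCS] M Bestvina, T Church, J Souto, *Some groups of mapping classes not realized by diffeomorphisms*, Comment. Math. Helv. 88 (2013).

[BS] J S Birman, C Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).

[BHW] J Bowden, S Hensel, R Webb, *Quasi-morphisms on surface diffeomorphism groups*, J. Amer. Math. Soc. 35 (2022).

[BIP] D Burago, S Ivanov, L Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008).

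[Ca] D Calegari, *Circular groups, planar groups, and the Euler class*, Geom. Topol. Monogr. 7 (2004).

[CB] A Casson, S Bleiler, *Automorphisms of surfaces after Nielsen and Thurston*, Cambridge University Press (1988).

[EE] C Earle, J Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).

[EK] R Edwards, R Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).

[FaN] E Fadell, L Neuwirth, *Configuration spaces*, Math. Scand. 10 (1962).

[FM] B Farb, D Margalit, *A primer on mapping class groups*, Princeton University Press (2012).

[GM] F Gardiner, H Masur, *Extremal length geometry of Teichmüller space*, Complex Variables Theory Appl. 16 (1991).

[GG1] D L Gonçalves, J Guaschi, *The braid groups of the projective plane*, Algebr. Geom. Topol. 4 (2004) 757–780.

[GG2] D L Gonçalves, J Guaschi, *Braid groups of non-orientable surfaces and the Fadell–Neuwirth short exact sequence*, J. Pure Appl. Algebra 214 (2010).

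[Iv] N V Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115 (1992).

[KL] A Kent, C Leininger, *Atoroidal surface bundles*, arXiv:2405.12067.

[Ke] S Kerckhoff, *The Nielsen realization problem*, Ann. of Math. 117 (1983).

[KM] D Kotschick, S Morita, *Signatures of foliated surface bundles and the symplectomorphism groups of surfaces*, Topology 44 (2005).

[Le] G Levitt, *Foliations and laminations on hyperbolic surfaces*, Topology 22 (1983).

[MT] K Mann, B Tshishiku, *Realization problems for diffeomorphism groups*, arXiv:1802.00490.

[Ma] V Markovic, *Realization of the mapping class group by homeomorphisms*, Invent. Math. 168 (2007).

[McP] J McCarthy, A Papadopoulos, *Dynamics on Thurston's sphere of projective measured foliations*, Comment. Math. Helv. 64 (1989).

[Mo] S Morita, *Characteristic classes of surface bundles*, Invent. Math. 90 (1987).

[Mu] J Munkres, *Obstructions to the smoothing of piecewise-differentiable homeomorphisms*, Ann. of Math. 72 (1960).

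[Pa] A Papadopoulos, *Difféomorphismes pseudo-Anosov et automorphismes symplectiques de l'homologie*, Ann. Sci. École Norm. Sup. 15 (1982).

[PH] R Penner, J Harer, *Combinatorics of train tracks*, Ann. of Math. Stud. 125 (1992).

[SY] R Schoen, S-T Yau, *On univalent harmonic maps between surfaces*, Invent. Math. 44 (1978).

[Sc] P Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978); correction, 32 (1985).

[Wi] R F Williams, *The "DA" maps of Smale and structural stability*, Proc. Sympos. Pure Math. 14 (1970).
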